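# Limits of effectivisation of the Riemann theorem: the algebraic domains with a differentially algebraic conformal map

Claude

*Autonomous unpublished manuscript*

**1.** Let $D$ be a Jordan domain on the Riemann sphere, and let $w(z)$ be a conformal map of $D$ onto the upper half-plane $\mathbb H$. For an analytic boundary, [1] expresses the Riemann map through a solution of the dispersionless 2D Toda hierarchy, whose times $t_k$ are harmonic moments. The Taylor coefficients of this solution are computed in [2], and its convergence is studied in [3]. The answer is an infinite series. Here we determine when the Riemann theorem is effective in finite terms, for all domains bounded by finitely many real algebraic arcs.

We understand "finite terms" very widely. A function is *differentially algebraic* if it satisfies a nontrivial polynomial equation
$$P(z,w,w',\dots,w^{(n)})=0.\tag1$$
This class contains the elementary, elliptic, hypergeometric, modular and Painlevé functions. It is closed under algebraic operations, integration, composition and inversion [4]. A function outside it has no finite expression by these means.

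The classical explicit maps, for circular polygons and for the ellipse, come from the reflection method of Schwarz [5]. They satisfy
$$\{w,z\}+Q(w)\,w'^2=R(z),\qquad \{w,z\}=\frac{w'''}{w'}-\frac32\Bigl(\frac{w''}{w'}\Bigr)^2,\tag2$$
with $Q$ rational and $R$ algebraic. We prove that any equation (1) for the Riemann map forces an equation (2), and we find all domains for which this happens.

Consider pairs $(X,\Gamma)$ of three types.

* I. $X$ is the Riemann sphere and $\Gamma$ is a finite group of Möbius transformations.
* II. $X=\mathbb C$ and $\Gamma$ is a discrete group of orientation-preserving motions with compact quotient.
* III. $X=\mathbb H$ and $\Gamma$ is an arithmetic Fuchsian group.

Let $M$ be the compact Riemann surface $X/\Gamma$, with cusps added. We call $D$ *special* if there is a nonconstant algebraic map $A:D\to M$, single-valued and holomorphic in $D$, with the following property. The multivalued lift $\tau$ of $A$ to $X$ carries $\partial D$, cut into finitely many arcs, into circles (type I), straight lines (type II) or geodesics (type III).

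Type I contains the circular polygons ($\tau=z$), the ellipses ($z=\tau+1/\tau$) and all domains with algebraic $w$. Type II contains the images of small polygons with rational slopes under the function $\wp$ with periods $1,i$. Type III contains the images under the modular function $j$ of small polygons with sides $a|\tau|^2+b\operatorname{Re}\tau+c=0$, where $a,b,c\in\mathbb Z$. These sides become algebraic by the modular equations (cf. [6]).

Our theorem says that **$w$ is differentially algebraic if and only if $D$ is special**. It follows, for example, that ellipses are the only analytic curves with finitely many nonzero moments $t_k$ whose interior map is differentially algebraic.

Domains with algebraic $w$ are studied in [7], and definability of $w$ in o-minimal structures in [8]. The passage from (1) to a Schwarzian equation follows an idea that Ritt [9] used for Poincaré functions; see also [10]. The main step, in sections 3 and 4, classifies the Schwarzian equations with infinitely many algebraic symmetries. For the uniformizing equation of a Fuchsian group this rests on the theorem of Margulis [11], as used in [12], [13]. Arbitrary Schwarzian equations are considered in [14]. Here the monodromy need not be discrete and the singularities may be irregular. Our use of local fields is modelled on [11] and [15].

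**2.** After a Möbius change of $z$ we may assume that $D$ is bounded. Let $K_D$ be the field of algebraic functions that are single-valued and meromorphic in $D$, and let $\mathbb K$ be its algebraic closure. We consider automorphisms of $\mathbb K$ that act on $\mathbb C$ trivially (*linear* ones) or by conjugation (*antilinear* ones).

A *projective connection* $R$ assigns to each $x\in\mathbb K\setminus\mathbb C$ an element $R_x\in\mathbb K$, so that $R_z=R_x(dx/dz)^2+\{x,z\}$. Automorphisms act on connections by $(gR)_{gx}=g(R_x)$.

Near all but finitely many points $a\in\partial D$, the boundary is a smooth arc $\bar z=S(z)$ with $S$ algebraic, and $w$ is finite and conformal. Expansion in powers of $w-w(a)$ embeds $K_D$ in the field of convergent Puiseux series. Fix an extension of this embedding to $\mathbb K$. Conjugation of the coefficients is the same as conjugation of the values on the boundary arc $w>w(a)$. It sends $z$ to $S(z)$, so it induces an antilinear involution $\iota_a$ of $\mathbb K$. Let $G_D$ be the group generated by all $\iota_a$ and by $\operatorname{Gal}(\mathbb K/K_D)$.

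Let $\mathcal A=\mathbb K[W,W_1,W_2,\dots]$ be the ring of differential polynomials, with $W_k=d^kW/dz^k$. Automorphisms act on it by $gW_k=d^kW/d(gz)^k$ and $gW=W$.

**Lemma 1.** *If $w$ is differentially algebraic, it satisfies an irreducible equation $P\in\mathcal A$ such that $gP=\lambda_gP$, with $\lambda_g\in\mathbb K$, for all $g\in G_D$.*

Proof: Let $I$ be the kernel of the substitution $W=w$ in the Puiseux field at $a$. Conjugation of coefficients fixes $w$, so $\iota_aI=I$.

The field $K_D$ is algebraically closed in the field of all meromorphic functions on $D$. Hence $K_D(w,w',\dots)$ and $\mathbb K$ are linearly disjoint over $K_D$, and $I$ is spanned by relations with coefficients in $K_D$. So $I$ is independent of $a$ and invariant under $G_D$.

Take the least $n$ for which $I\cap\mathbb K[W,\dots,W_n]\ne0$. This intersection is an invariant prime ideal of height one. Let $P$ be its generator. $\square$

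**Lemma 2.** *If $w$ is differentially algebraic, then $G_D$ preserves a projective connection $R$. In particular $R_z\in K_D$.*

Proof: If $n=0$, then $w\in K_D$ and we take $R_z=\{w,z\}$. Let $n\ge1$.

An invariant differential $b\,(dz)^k$, with $b\neq0$ and $k\ne0$, gives the invariant connection $\{\int b^{1/k}dz,z\}$. An invariant affine connection $\eta$, that is, a quantity transforming as $t''/t'$, gives $\eta'-\eta^2/2$. So it suffices to find any one of these objects.

Since $P$ is irreducible and $w'\neq0$, there is a real $c$ such that $P_c=P|_{W=c}$ is not of the form $bW_1^k$. For $m\ge0$ let $L_m$ be the $\mathbb K$-linear derivation of $\mathcal A$ that commutes with $d/dz$ and sends $W$ to $(W-c)^{m+1}$. It commutes with $G_D$ and acts on $\mathcal A/(W-c)=\mathbb K[W_1,W_2,\dots]$.

Let $E$ be the real vector space generated by $P_c$ under all $L_m$. Then $gF=\lambda_gF$ for all $F\in E$, so ratios of elements of $E$ are invariant. Since $L_0$ is the degree operator, $E$ contains the homogeneous components of its elements. If $P_c\in\mathbb K[W_1]$, the ratio of two of its monomials gives an invariant differential.

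Otherwise give $W_k$ the weight $k-1$, so that $L_m$ lowers weight by $m$. Choose a homogeneous $F\in E\setminus\mathbb K[W_1]$ of least weight, and let $k$ be its degree. Then
$$L_1F=2\alpha W_1^{k+1},\qquad L_2F=6\beta W_1^{k+2},\qquad\alpha,\beta\in\mathbb K,$$
and $L_iL_jF=0$ for $i,j\ge1$. For $m\ge3$ the operator $L_m$ is a multiple of $[L_1,L_{m-1}]$, so $L_mF=0$.

The common kernel of the $L_m$, $m\ge1$, consists of functions of $W_1$ alone. Indeed, $L_mW_j=0$ for $j\le m$, and $L_mW_{m+1}=(m+1)!\,W_1^{m+1}$. Therefore
$$F=W_1^k\Bigl(\alpha\frac{W_2}{W_1}+\beta\{W,z\}+\delta\Bigr),\qquad \delta\in\mathbb K,\quad(\alpha,\beta)\ne(0,0).$$
If $\alpha\beta\ne0$, then $L_2F/L_1F$ gives an invariant differential. If $\beta=0$, invariance of $F/L_1F$ says that $-\delta/\alpha$ is an invariant affine connection. If $\alpha=0$, invariance of $F/L_2F$ says that $-\delta/\beta$ is an invariant projective connection. $\square$

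**3.** In this section and the next, $R$ is an arbitrary projective connection and $G$ is the group of all linear automorphisms preserving it. We show that one of the following holds.

* (a) $G$ preserves a subfield $K_0\supsetneq\mathbb C$ that is finitely generated over $\mathbb C$.
* (b) $G$ preserves a line $\mathbb C\omega$, where $\omega\neq0$ is either $du/u$ with $u\in\mathbb K$, or an algebraic pullback of the holomorphic differential of an elliptic curve.
* (c) A solution of $\{\tau,z\}=R_z$ is the lift to $\mathbb H$ of an algebraic map into the quotient of $\mathbb H$ by an arithmetic group.

Let $K\subset\mathbb K$ be a finite extension of $\mathbb C(z,R_z)$, and let $Y$ be its compact Riemann surface. A *symmetry* is a compact Riemann surface $Z$ with nonconstant maps $p_1,p_2:Z\to Y$ such that $p_1^*R=p_2^*R$. Each $g\in G$ gives a symmetry $Z(g)$. Its field is $K\cdot gK$, and $p_1^*,p_2^*$ are the inclusion and $g$. A space of functions or differentials on $Y$ is $G$-invariant if its two pullbacks to every $Z(g)$ coincide.

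**Lemma 3.** *Let $\Sigma\subset Y$ be finite, and let $\chi$ be a homomorphism of $\pi_1(Y\setminus\Sigma)$ to an abelian group, with infinite image. Suppose that on each $Z(g)$ we have $p_1^{-1}\Sigma=p_2^{-1}\Sigma$, and that $\chi p_{1*}$ and $\chi p_{2*}$ differ by an automorphism of this abelian group. Then (a) or (b) holds.*

Proof: Compose $\chi$ with all homomorphisms to $\mathbb R$. This gives an invariant space $V\subset H^1(Y\setminus\Sigma,\mathbb R)$, spanned by integral classes. Its dimension is the rank of the image of $\chi$.

Every real class is the class of $\operatorname{Re}\omega$ for a unique differential $\omega$ that is holomorphic off $\Sigma$ and has at most simple poles, with imaginary residues. This correspondence commutes with pullback. So the differentials attached to $V$ span a nonzero invariant complex space. If its dimension is at least two, their ratios generate a field as in (a).

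Otherwise this space is a line $\mathbb C\omega$, and the period homomorphism of $\omega$ again satisfies the hypotheses. If the period group has rank one, then $\omega$ is a multiple of some $du/u$.

If the rank is at least two, repeat the construction with the period homomorphism. We get either (a), or a space $V'$ mapped isomorphically onto a complex line $\mathbb C\omega'$. In the second case both $\omega'$ and $i\omega'$ have imaginary residues, so $\omega'$ is holomorphic. Its real and imaginary parts form a basis of $V'$. Hence its periods form a lattice, which is (b). $\square$

The solutions $\tau$ of $\{\tau,z\}=R_z$ differ by Möbius transformations. Their monodromy $\rho$ on $Y$ has a finitely generated image $\Gamma\subset PSL_2(\mathbb C)$. By Selberg's lemma we may enlarge $K$ so that $\Gamma$ is torsion free and its Zariski closure $H$ is connected.

Let $\Sigma$ be the finite set of points near which $\tau$ is not single-valued and meromorphic, and put $Y^\circ=Y\setminus\Sigma$. As $\Gamma$ is torsion free, $p_1^{-1}\Sigma=p_2^{-1}\Sigma$ for every symmetry. Let $Z^\circ$ be the complement of this set. There is a Möbius transformation $m$ such that
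$$\tau p_2=m\,\tau p_1,\qquad \rho p_{2*}=m\,(\rho p_{1*})\,m^{-1}.\tag3$$
The images of $\rho p_{i*}$ have finite index in $\Gamma$. So $m$ commensurates $\Gamma$ and normalizes $H$. The group $H$ is either solvable or equal to $PSL_2(\mathbb C)$.

**Lemma 4.** *If $H$ is solvable, then (a) or (b) holds.*

Proof: If $H\ne1$, apply Lemma 3 to the composition of $\rho$ with $H\to H/[H,H]$.

Let $H=1$, so that $\tau$ is single-valued. If $\Sigma$ is empty, the field $\mathbb C(\tau)$ gives (a). The elements $g\in G$ with $m=1$ form a normal subgroup $N$ containing $U=\operatorname{Gal}(\mathbb K/K)$. If $[N:U]<\infty$, the fixed field of $N$ gives (a). So let $\Sigma\ne\emptyset$ and $[N:U]=\infty$.

At a point of $\Sigma$ the function $\tau$ has an essential singularity. Hence $R_x$ has a pole of order $k\ge3$ in a local coordinate $x$. Under pullback, $k-2$ is multiplied by the ramification index.

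Suppose $U\subset N_1\subset N$ and $e=[N_1:U]$ is finite. Then $R$ descends to the fixed field of $N_1$, over which $K$ has degree $e$. Thus $e\le\sum_\Sigma(k-2)$. It follows that $U$ and finitely many elements $g_i\in N$ generate a group in which $U$ has infinite index. Put
$$F=U\cup\bigcup_i Ug_i^{\pm1}U,\qquad b_n=|F^n/U|.$$
The numbers $b_n$ are finite and strictly increasing. For $y\in Y^\circ$ outside a countable set, $b_n$ is the number of points reached from $y$ in at most $n$ steps along the symmetries $Z(g_i^{\pm1})$.

We claim that $b_n=O(n)$. Near $\Sigma$ put $T=|\int R_x^{1/2}dx|$, with $|\arg x|\le\pi$, and put $T=0$ elsewhere. Other choices of the primitive change $T$ by a bounded amount. In a local coordinate $s$ at a puncture of $Z^\circ$, the two pullbacks of $R_xdx^2$ have poles of order at least three and differ by $O(s^{-2})ds^2$. Up to sign, their square roots differ by $O(|s|^{-1/2})ds$. Hence $Tp_1-Tp_2$ is bounded on $Z^\circ$. So our $b_n$ points satisfy $\tau=\tau(y)$ and $T\le T(y)+Cn$.

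Near $\Sigma$, the roots of $\tau=c$ are zeros of $\psi=(\tau-c)(d\tau/dx)^{-1/2}$. This function solves $\psi''+\frac12R_x\psi=0$, and $\psi^2$ is holomorphic in the punctured disk. Gronwall's inequality gives $\log|\psi|\le C|x|^{1-k/2}$, and $T$ is comparable to $|x|^{1-k/2}$. By Jensen's formula there are $O(t)$ roots with $T\le t$. This proves the claim.

Thus $b_n-b_{n-1}$ is bounded along a subsequence. The sets $F^n\setminus F^{n-1}$ are disjoint symmetric unions of double cosets of $U$. They give infinitely many irreducible curves of bounded bidegree in $Y\times Y$ on which $p_1^*R=p_2^*R$. This condition is constructible in the Chow variety, so it holds on a nonconstant one-parameter algebraic family of curves.

Locally these curves are graphs of maps $\varphi_s$. For a general $s_0$, the derivative of $\varphi_{s_0}^{-1}\varphi_s$ at $s=s_0$ is a nonzero algebraic vector field $\xi$ preserving $R$. Every vector field preserving $R$ has the form $q(\tau)\,d/d\tau$ with $\deg q\le2$. Since $\tau$ is transcendental, the algebraic ones form a single line.

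Hence $G$ preserves the line spanned by the differential $\omega$ dual to $\xi$. Enlarge $K$ so that $\omega$ is meromorphic on $Y$. If $\omega=du$, the field $\mathbb C(u)$ gives (a). Otherwise Lemma 3 applies to the poles and periods of $\omega$. $\square$

**4.** Now let $H=PSL_2(\mathbb C)$. Let $\hat Y\to Y^\circ$ be the covering defined by $\ker\rho$. Its deck group is $\Gamma$, and $\tau$ is an equivariant meromorphic function on $\hat Y$.

For a symmetry $Z$, let $\hat Z\to Z^\circ$ be the covering defined by $\ker\rho p_{1*}=\ker\rho p_{2*}$. The maps $p_i$ lift to finite proper maps $\hat p_i:\hat Z\to\hat Y$. Each pair of lifts satisfies $\tau\hat p_2=m\,\tau\hat p_1$ for some $m$. We call it a *lifted symmetry with multiplier* $m$. Lifted symmetries can be inverted, and composed by taking components of fibre products. So their multipliers form a group $\Lambda$, which contains and commensurates $\Gamma$.

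Call a meromorphic or real harmonic function $h$ on $\hat Y$ *basic* if $h\hat p_1=h\hat p_2$ for every lifted symmetry with multiplier $1$. For example, $\tau$ is basic. Identify two points of $\hat Y$ if all basic functions take equal values at them, and let $B$ be the quotient. This is a variant of Royden's construction [16].

**Lemma 5.** *$B$ is a Riemann surface and $\hat Y\to B$ is holomorphic. The group $\Lambda$ acts faithfully on $B$ by automorphisms, and $\hat p_2=m\hat p_1$ as maps to $B$.*

Proof: The quotient is Hausdorff, since continuous functions separate its points. The basic meromorphic functions form a field. For $y\in\hat Y$ choose in it a function $t$ of least positive order $e$ at $y$, and write $t=x^e$ in a coordinate disk.

The orders at $y$ of all elements of the field are multiples of $e$. Subtracting monomials in $t$ successively, we see that each of them is a meromorphic function of $t$ in this disk. If $h$ is basic and harmonic, then $\partial h/d\tau$ is basic and meromorphic, so $h$ is also a function of $t$.

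At a point identified with $y$ we get the same valuation ring, and therefore the same expansions in $t$. So the projection is open and the functions $t$ are charts on $B$.

Take a lifted symmetry with multiplier $m$ and a basic function $h$. Composing the symmetry with its inverse gives multiplier $1$. Hence $h\hat p_2=h'\hat p_1$ for a function $h'$ on $\hat Y$. Conjugation preserves multiplier $1$, so $h'$ is basic. The map $h\mapsto h'$ is a bijection depending only on $m$, and it induces the required automorphism of $B$. The action is faithful because $\tau$ is equivariant and nonconstant. $\square$

We need three known results.

* (T) [17, Lemma 4.1]. Let $k_0$ be a finitely generated field, and let $\lambda\in k_0^*$ be of infinite order. Then $k_0$ embeds in a local field $k$ in which $|\lambda|\ne1$.
* (LS) [18]. Let $y$ be a point of a Galois covering, with group $\Gamma$, of a hyperbolic surface of finite area. There is a probability measure $\mu$ on $\Gamma$, positive on every element, such that $h(y)=\sum\mu(\gamma)h(\gamma y)$ for all bounded harmonic $h$.
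* (F) Furstenberg's theorem; see [19, Chapter 4] for local fields. Let a countable group $\Gamma\subset PGL_2(k)$ have no finite orbit on $\mathbb P^1(k)$ and contain an element with eigenvalues of different absolute values. Let $\mu$ be a probability measure positive on every element of $\Gamma$. Then exactly one probability measure $\nu$ on $\mathbb P^1(k)$ satisfies $\nu=\sum\mu(\gamma)\gamma\nu$, and it has no atoms.

**Lemma 6.** *An element $\gamma\ne1$ of $\Gamma$ that is not parabolic in $PSL_2(\mathbb C)$ has no fixed point on $B$.*

Proof: The ratio $\lambda$ of the eigenvalues of $\gamma$ is not a root of unity. Apply (T) to the field generated by these eigenvalues and the matrix entries of $\Gamma$. Then $\Gamma$ acts on $\mathbb P^1(k)$. It is still Zariski dense, so it and its subgroups of finite index satisfy the hypotheses of (F).

The measurable $\Gamma$-equivariant maps $y\mapsto\nu_y$ from $\hat Y$ to probability measures on $\mathbb P^1(k)$ form a nonempty convex weak-$*$ compact set. The heat semigroup of the hyperbolic metric acts on this set by commuting continuous affine maps. As in [20], the Markov–Kakutani theorem gives a fixed point. Thus there is an equivariant family for which $y\mapsto\int\phi\,d\nu_y$ is harmonic for every continuous real $\phi$. By (LS) and (F) such a family is unique, and its measures have no atoms.

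Take a lifted symmetry with multiplier $1$. The families $\nu_{\hat p_1}$ and $\nu_{\hat p_2}$ on $\hat Z$ are harmonic. By (3), they are equivariant for the same action of the deck group of $\hat Z$, which is a subgroup of finite index in $\Gamma$. By (LS) and (F), now applied to $\hat Z$, they coincide. So the functions $\int\phi\,d\nu_y$ are basic, and $\nu$ descends to $B$.

If $\gamma$ fixed a point $b\in B$, it would preserve $\nu_b$. Since $|\lambda|\ne1$, every $\gamma$-invariant probability measure on $\mathbb P^1(k)$ is carried by the two fixed points of $\gamma$. But $\nu_b$ has no atoms. $\square$

**Lemma 7.** *If $H=PSL_2(\mathbb C)$, then (a) or (c) holds.*

Proof: By Lemma 6, $B$ is not the sphere. It is not a plane, a punctured plane, a torus, a punctured disk or an annulus, since these have solvable automorphism groups. So $B$ is hyperbolic, and either $\operatorname{Aut}B$ acts properly discontinuously or $B=\mathbb H$.

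Let $B=\mathbb H$. An element $\gamma\neq1$ of $\Gamma$ with a fixed point in $B$ would be an irrational rotation. The identity $\tau\gamma=\gamma\tau$ at this point would show that the Möbius transformation $\gamma$ has a fixed point with derivative different from $1$. Then $\gamma$ would not be parabolic, contrary to Lemma 6. So $\Gamma$ has no elliptic elements and is not dense in $\operatorname{Aut}\mathbb H$. Since it is not virtually solvable, it is discrete.

In both cases $B/\Gamma$ is a hyperbolic surface, and $Y^\circ$ maps holomorphically onto it. By the Schwarz lemma it has finite area. By Picard's theorem the map extends to the compactifications.

If $\Lambda$ is discrete in $\operatorname{Aut}B$, then $[\Lambda:\Gamma]<\infty$. The function field of the compactification of $B/\Lambda$ is then fixed by $G$, which is (a).

Otherwise $B=\mathbb H$ and $\Lambda$ is dense in $PSL_2(\mathbb R)$. By the theorem of Margulis [11, Chapter IX], a lattice of infinite index in its commensurator is arithmetic. So $\Gamma$ is arithmetic. Let $t$ be the coordinate on $B=\mathbb H$. The differential $\{\tau,t\}dt^2$ is invariant under $\Lambda$, hence under $PSL_2(\mathbb R)$, hence zero. So we may take $\tau=t$, which is (c). $\square$

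**5.** We return to the domain $D$.

**Lemma 8.** *If $G_D$ preserves a projective connection $R$, then $D$ is special.*

Proof: Put $K_R=\mathbb C(z,R_z)\subset K_D$, and let $\iota$ be one of the $\iota_a$. Then $\iota$ normalizes $G$, and $G$ contains $\operatorname{Gal}(\mathbb K/K_R)$ and all $\iota\iota_a$. By Lemmas 4 and 7 there are three cases.

*Case (a).* The field $K_1=K_0\cdot\iota K_0$ is preserved by $G$ and by all $\iota_a$. Let $Y_1$ be its Riemann surface. The group $\operatorname{Gal}(\mathbb K/K_R)$ acts on $K_1$ through a finite group $\Phi$, whose fixed field lies in $K_D$. This defines an algebraic holomorphic map $A:D\to Y_1/\Phi$. A lift of $A$ to $Y_1$ sends the boundary arc at $a$ into the fixed set of the antiholomorphic involution induced by $\iota_a$.

If $Y_1$ has genus $0$, this set is a circle and $D$ is of type I. If the genus is $1$, it consists of straight lines and $D$ is of type II, with $\Gamma$ the group of lifts of $\Phi$ to $\mathbb C$.

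If the genus is greater, $G$ acts on $K_1$ through a finite group. Its fixed field lies in $K_D$, and all $\iota_a$ agree on it. Choose in this field a nonconstant $A$ fixed by $\iota$. Then $A$ is real on $\partial D$, so $D$ is of type I with trivial $\Gamma$.

*Case (b).* If $\iota\omega\notin\mathbb C\omega$, the field $\mathbb C(\iota\omega/\omega)$ returns us to case (a). So let $\iota_a\omega=c_a\omega$, where necessarily $|c_a|=1$. Then $t=\int\omega$ sends the boundary arcs into straight lines.

Choose $Y$ Galois over $K_R$, with group $\Phi$, so that $u$ or the map to the elliptic curve is defined on $Y$. Let $\Pi$ be the period group of $\omega$ on $Y$. Since $\Phi$ preserves $\mathbb C\omega$, it acts on $t\bmod\Pi$ by a finite group of motions. If $\Pi$ is a lattice, $D$ is of type II.

If $\Pi$ is cyclic, rescale $\omega$ so that $\Pi=2\pi i\mathbb Z$, and put $\tau=e^t$. Then $\Phi$ acts by maps $\tau\mapsto c\tau^{\pm1}$. Comparison of residues shows that $c_a$ is rational, so $c_a=\pm1$. Hence $|\tau|$ or $\arg\tau$ is constant on each arc, and $D$ is of type I.

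*Case (c).* The values of the analytic continuations of $\tau$ form a dense subset of $\mathbb H$. So the monodromy group of $\tau$ over $K_R$ preserves $\mathbb H$. It contains the group of Lemma 7 with finite index, so it is arithmetic. Modulo this group, $\tau$ defines an algebraic map $A$ that is single-valued in $D$.

Since $\iota_aR=R$, we have $\overline{\tau(\overline{S(z)})}=m\,\tau(z)$ near a general boundary point, for some Möbius transformation $m$. As $S$ is algebraic, the continuations of the left side take a dense set of values in the lower half-plane, and no others. So $\tau\mapsto\overline{m\tau}$ is an anticonformal isometry of $\mathbb H$. It fixes the image of the boundary arc, which therefore lies on a geodesic. Thus $D$ is of type III. $\square$

**Lemma 9.** *If $D$ is special, then $w$ satisfies (2), with $Q$ rational and real, and $R$ algebraic and meromorphic in $D$.*

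Proof: The Schwarzian of the inverse of $X\to M$ is a meromorphic connection on $M$. So $R=\{\tau,z\}$ is algebraic and meromorphic in $D$. Put
$$Q(w)=\{\tau,w\}=R(z)\,z'(w)^2+\{z,w\}.$$
Then (2) holds. The function $Q$ is meromorphic in $\mathbb H$, with finitely many poles. Since $\tau$ sends the boundary arcs into circles, $Q$ is analytic and real on the real axis outside a finite set. By reflection it extends to the sphere minus a finite set.

Let $b$ be an exceptional real point. After a real Möbius change of $w$ we may take $b=0$. For $w\in\mathbb H$ near $0$, the distortion theorems give
$$|z'|\le\frac C{\operatorname{Im}w},\qquad|\{z,w\}|\le\frac C{(\operatorname{Im}w)^2},\qquad\operatorname{dist}(z,\partial D)\ge\frac{(\operatorname{Im}w)^2}C.$$
Since $R$ is algebraic, $|Q|\le C|\operatorname{Im}w|^{-n}$ on both sides of the axis, for some integer $n$.

Apply the maximum principle to $Q(w)(w^2-r^2/4)^n(w^2-4r^2)^n$ in the annulus $r/2\le|w|\le2r$. It gives $|Q|\le C'r^{-n}$ on $|w|=r$. So $b$ is at most a pole, and $Q$ is rational. $\square$

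**Lemma 10.** *Let $\gamma$ be an analytic Jordan curve with interior $D_+\ni0$ and exterior $D_-$. Suppose its exterior harmonic moments satisfy $t_{n+1}\ne0$ and $t_k=0$ for $k>n+1$, where $n\ge2$. Then $D_+$ is not special.*

Proof: Up to sign, the numbers $kt_k$ are the Taylor coefficients of the part of the Schwarz function $S$ that is holomorphic in $D_+$ [1]. So $S$ extends to $D_-$, with a single pole, of order $n$, at infinity. Let $z=\varphi(\zeta)$ map $|\zeta|>1$ conformally onto $D_-$, with $\varphi'(\infty)=r>0$. The identity $\bar\varphi(1/\zeta)=S(\varphi(\zeta))$ gives
$$\varphi(\zeta)=r\zeta+a_0+\dots+a_n\zeta^{-n},\qquad a_n\ne0.$$
In particular $\gamma$ is algebraic.

*Types II and III.* Put $\sigma(z)=\overline{S(z)}$ on $D_-$ and $E_0=D_+$. Let $E_1$ be the component of $\sigma^{-1}E_0$ adjacent to $\gamma$. It omits a neighbourhood of infinity, so it has a boundary arc in $D_-$. Across this arc lies a component $E_2$ of $\sigma^{-1}E_1$. Lifting the common arcs repeatedly, we get disjoint domains $E_k$ such that $E_{k+1}$ adjoins $E_k$ and $\sigma$ maps it properly onto $E_k$.

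Let $\varrho$ be the pullback by $\tau$ of the area form of $X$. It is single-valued in $D_+$, and reflection in $\gamma$ preserves it. By analytic continuation along the chain, the form $(\sigma^k)^*\varrho$ on $E_k$ is locally the pullback of area by a branch of $A$. The map $A$ is algebraic and $M$ has finite area, so these forms have finite total mass. But each of them has mass at least $\varrho(D_+)>0$, a contradiction.

*Type I.* Here $\tau\in\mathbb K$. The involution $\iota$ and the elements of $\operatorname{Gal}(\mathbb K/K_{D_+})$ send $\tau$ to Möbius transforms of itself. Let $v$ be a valuation of $\mathbb K$, trivial on $\mathbb C$, with $v(z)<0$. Put
$$\theta(v)=v(m\tau)/|v(z)|,$$
where $m$ is any Möbius transformation with $v(m\tau)>0$. This number is positive and independent of $m$, and it takes finitely many values. Choose $v$ with maximal $\theta$ and $v(z)=-1$.

The conjugates of $S$ over $\mathbb C(z)$ are the elements $\bar\varphi(1/\zeta)$ with $\varphi(\zeta)=z$. One of them has valuation $-n$, and the others have valuation $-1/n$.

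The function $S$ is not meromorphic in $D_+$. Otherwise it would be rational of degree at least $2$, with $\bar S\circ S$ the identity. So $v(gS)=-1/n$ for some $g\in\operatorname{Gal}(\mathbb K/K_{D_+})$. Since $\iota z=S$, we get $\theta(v\circ g\circ\iota)=n\,\theta(v)$, which contradicts maximality. $\square$

Elimination of $R$ turns (2) into an equation (1). Therefore Lemmas 2, 8 and 9 yield the main result.

**Theorem.** *Let $D$ be a Jordan domain bounded by finitely many real algebraic arcs, and let $w$ map it conformally onto the upper half-plane. The following conditions are equivalent.*

1. *The function $w$ satisfies an algebraic differential equation.*
2. *The function $w$ satisfies $\{w,z\}+Q(w)w'^2=R(z)$, with $Q$ rational and real, and $R$ algebraic and meromorphic in $D$.*
3. *The domain $D$ is special: an algebraic map, holomorphic in $D$, takes its sides to circles on a finite quotient of the sphere, to straight lines on a compact quotient of the plane, or to geodesics on an arithmetic quotient of the half-plane.*

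**Corollary.** *(i) Let an analytic Jordan curve have finitely many nonzero moments $t_k$. Its interior Riemann map is differentially algebraic if and only if the curve is an ellipse, circles included.*

*(ii) Let $d\ge4$. For almost every real polynomial $P(x,y)$ of degree at most $d$ near $x^2+y^2-1$, the Riemann map of the interior of the oval $P=0$ near the unit circle satisfies no algebraic differential equation.*

Proof: If $t_k=0$ for $k>2$, then $\varphi=r\zeta+a_0+a_1\zeta^{-1}$ and the curve is an ellipse. So (i) follows from the Theorem and Lemma 10.

For (ii), solve $P(\operatorname{Re}f,\operatorname{Im}f)=0$ on $|\zeta|=1$ for $f=\sum_{k\ge1}c_k\zeta^k$, with $c_1$ real and $\sum k|c_k|<\infty$. At $P=x^2+y^2-1$ and $f=\zeta$, the linearization $\delta f\mapsto2\operatorname{Re}(\delta f/\zeta)$ is invertible. So the inverse Riemann map $f$ depends real-analytically on $P$ in a small ball.

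An equation (1) for $f$ of order and degree at most $N$ is a linear dependence among finitely many power series. It therefore defines a real-analytic subset of the ball.

By (i), this subset omits the curve $z=\zeta+a\zeta^{-2}$, $|\zeta|=1$, for small real $a\ne0$. That curve lies in the ball, since its equation is
$$(1+3a^2)p+a^2p^2+6a^2-2a^4=2a\operatorname{Re}z^3,\qquad p=|z|^2-1-a^2.$$
Hence each of these countably many subsets has measure zero. $\square$

**Remark.** Condition 3 describes all special domains. We do not give an algorithm that decides, from the equations of the sides, whether the map $A$ exists.
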